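\documentclass[a4paper]{article}
\usepackage{amsthm,amssymb,amsmath,enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{example}[theorem]{Example}

\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Kinf}{K^{\aleph_0}}
\newcommand{\cN}{\mathcal N}
\newcommand{\cC}{\mathcal C}

\title{Forcing complete minors in unimodular graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Unimodular random graphs are infinite graphs for which an average degree can be defined. We show that every unimodular random network without an infinite complete minor is a local limit of finite networks. Thus the Aldous--Lyons conjecture, which is false in general, holds for planar graphs and in every other proper minor-closed class, whatever the number of ends. The proof also yields an average degree condition that forces large complete minors in unimodular graphs of bounded degree with countably many ends.
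\end{abstract}

\section{Introduction}

In a finite graph, density alone produces large complete minors. The order of magnitude of the density needed was found by Kostochka and by Thomason. We write $H\preceq G$ if $H$ is a minor of $G$.

\begin{theorem}[\cite{Kos,Tho}]\label{thm:finite}
There is a constant $c_1$ such that, for all $k\geq2$, every finite graph of average degree at least $c_1k\sqrt{\log k}$ has a $K^k$ minor.
\end{theorem}

The regular trees show that an infinite version needs some hypothesis at infinity. Such hypotheses were given by Stein~\cite{St} and Diestel~\cite{DForce} for locally finite graphs, and by Stein and Zamora~\cite{SZ} for graphs with countably many ends.\footnote{An \emph{end} is a class of rays, two rays being equivalent if no finite vertex set separates their tails. An end is \emph{thin} if it does not contain infinitely many disjoint rays. For undefined terms see~\cite{DBook}.} They assign degrees to the ends and work with the minimum degree, since an arbitrary infinite graph has no average degree. Here we ask what forces complete minors in the infinite graphs that do have one.

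A \emph{network} is a locally finite simple graph whose vertices and half-edges carry marks from a complete separable metric space. A random connected network $G$ with root $o$ is \emph{unimodular}~\cite{AL} if
\begin{equation}\label{mtp}
\E\sum_{v\in V(G)}f(G,o,v)=\E\sum_{v\in V(G)}f(G,v,o)
\end{equation}
for every non-negative Borel function $f$ on the isomorphism classes of doubly rooted networks. Its \emph{average degree} is $d(G):=\E\deg(o)$. Finite networks with a uniformly random root are unimodular, and so are Cayley graphs and their percolation clusters.

Two rooted networks are considered close if they have isomorphic large balls around their roots, with nearly equal marks. A unimodular network is \emph{sofic} if it is a limit in distribution of finite networks with uniformly random roots. Aldous and Lyons~\cite{AL} asked whether all unimodular networks are sofic, and Bowen, Chapman, Lubotzky and Vidick~\cite{BCLV,BCV} showed that they are not.

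Excluding a minor helps. Unimodular trees are sofic~\cite{BLS,EL}, and so are simply connected planar maps~\cite{AHNR} and one-ended planar graphs~\cite{Tim}. Further classes of planar graphs are covered by~\cite{CGMT,JS}. The strongest result for general excluded minors that we know of is due to Sol\'e-Pi.

\begin{theorem}[\cite{SP}]\label{thm:SP}
A unimodular graph that excludes a fixed finite minor is sofic if it is one-ended or quasi-transitive.
\end{theorem}

As in~\cite{SZ}, the difficulty lies with graphs that have uncountably many ends. For these, the question has to our knowledge been open even in the planar case. Our main result needs no assumption on the ends, and it excludes only the infinite complete graph.

\begin{theorem}\label{thm:main}
Every unimodular network that is not sofic has a $\Kinf$ minor with positive probability.
\end{theorem}

In particular, every unimodular network in a proper minor-closed class is sofic. No bound on the degrees or on their expectation is required.

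The structure found in the proof also gives a degree condition. The \emph{free uniform spanning forest} of $G$ is the weak limit of the uniform spanning trees of finite connected subgraphs that exhaust $G$. Let $d_F(G)$ be the expected degree of $o$ in this forest. It equals $d(G)$ for a tree and $2$ for a Euclidean lattice, and we use it to measure how much density escapes to infinity.

\begin{theorem}\label{thm:degree}
Let $G$ be a unimodular graph of bounded degree with countably many ends, and let $d(G)-3d_F(G)>m$. Then with positive probability, $\Kinf\preceq G$ or $G$ has a finite subgraph of average degree greater than $m$.
\end{theorem}

Combined with Theorem~\ref{thm:finite}, this gives an average degree counterpart of the theorem of Stein and Zamora.

\begin{corollary}
If $G$ is a unimodular graph of bounded degree with countably many ends and $d(G)>3d_F(G)+c_1k\sqrt{\log k}$, then $K^k\preceq G$ with positive probability.
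\end{corollary}

The factor $3$ is best possible, and with this factor the assumption on the ends cannot be dropped (Section~\ref{sec:disc}). We do not know whether a factor depending on $k$ would do in general.

\begin{problem}
Is there a function $f$ such that every unimodular graph with $f(k)\,d_F(G)< d(G)<\infty$ has a $K^k$ minor with positive probability?
\end{problem}

To prove Theorem~\ref{thm:main}, we cut the graph into $4$-connected pieces. A non-planar piece has only thin ends once we contract it onto its smallest non-planar subgraphs, and this allows us to replace it by a tree. What remains is planar. We approximate it by covering graphs in which only the short cycles stay closed, and these covers can in turn be replaced by trees.

Several ingredients have precedents. Thomassen~\cite{ThHad} found $\Kinf$ minors in one-ended non-planar transitive graphs, and Esperet, Giocanti and Legrand-Duchesne~\cite{EGL} described all quasi-transitive graphs without such minors. Jard\'on-S\'anchez~\cite{JS} split Borel graphs along tree-decompositions. Our covers are a weighted form of the local covers of~\cite{DJKK}. Their planarity is a combinatorial version of an observation from the theory of planar covering surfaces~\cite{Mas}, and non-crossing geodesic cycles appear in~\cite{HM}.

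\section{Discussion of the hypotheses}\label{sec:disc}

The examples in this section are not used later.

\subsection{Topological minors and finite approximations}

Theorem~\ref{thm:main} has no analogue for topological minors. The non-sofic networks of~\cite{BCLV,BCV} have bounded degree, so they contain no subdivision of a large complete graph.

Nor can the approximating finite graphs be required to exclude a minor. Limits of such graphs of bounded degree are hyperfinite~\cite{BSS}, a notion recalled in Section~\ref{sec:degree}, and the $3$-regular tree is not.

\subsection{The factor 3 and the role of the ends}

The $n$-regular triangulation of the hyperbolic plane has one end, has no $\Kinf$ minor, and its finite subgraphs have average degree less than $6$. By Theorem~\ref{thm:AHNR} below it satisfies $d=n=3d_F$. Letting $n\to\infty$, we see that Theorem~\ref{thm:degree} fails with any factor smaller than $3$.

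\begin{example}
Let $G$ be the Cartesian product of the $n$-regular tree with $K^4$. It has tree-width at most $7$, so $K^9\not\preceq G$. Applying Theorem~\ref{thm:Gab} below to a random one of the four copies of the tree gives $d_F(G)=2+(n-2)/4$. As $d(G)=n+3$, the difference $d(G)-3d_F(G)=(n-6)/4$ is unbounded.
\end{example}

\section{Invariant constructions}

Let $G$ be a unimodular network. A random structure on $G$ is \emph{invariant} if~\eqref{mtp} remains true when $f$ may depend on it. Anything built from $G$ by independent random choices and without reference to the root is invariant, and all our constructions are of this kind. We mostly omit the words `almost surely'. By~\eqref{mtp}, an invariant map $V(G)\to V(G)$ has finite fibres, and an infinite $G$ has no invariant finite non-empty vertex set. Limits of sofic networks are sofic.

Every locally finite auxiliary graph has an invariant maximal independent set. Indeed, in each round let the undecided vertices draw random numbers, accept the local minima, and discard their neighbours. By removing such sets repeatedly we get an invariant proper colouring in which a vertex of degree $n$ has colour at most $n+1$.

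We often build an invariant graph $B$ whose vertices are copies of vertices of~$G$. If the number of copies of a vertex is bounded, we bias the law of $G$ by the number of copies of $o$ and root $B$ at a random one of them. The component of the root is then unimodular, and terms like `sofic' refer to this component.

A \emph{rewiring} of $G$ is an invariant connected locally finite graph $B$ consisting of a finite, non-zero number of copies of each vertex of $G$. Its edges need not be related to those of $G$. Let $B_n$ be the subgraph induced by the copies of those vertices that have at most $n$ copies. The next lemma is a version of the known fact~\cite{EL} that soficity does not depend on the choice of edges.

\begin{lemma}\label{lem:transfer}
Let $B$ be a rewiring of $G$. If every invariant marking of every $B_n$ is sofic, then $G$ is sofic.
\end{lemma}

\begin{proof}
For each $v\in V(G)$ choose a random copy $\sigma(v)$ and an independent uniform label in $\{1,\dots,q\}$. Mark $\sigma(v)$ with the label and the mark of $v$, and with a list that gives, for each edge $vw$, the label of $w$ and the mark of the half-edge at~$v$. Leave all other copies blank.

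Fix $L\in\N$. Given any network $F$ with marks of this kind, we define a network $\Phi(F)$ on its non-blank vertices. Say that $x$ points to $y\neq x$ if $y$ is the only vertex with its label within distance $L$ of $x$, and this label occurs exactly once in the list of $x$. Join two vertices if they point to each other, and read off the marks from their records. As $\Phi$ is a local operation and $B_n$ is sofic, $\Phi(B_n)$ is sofic. Its root is distributed as $\sigma(o)$, conditioned on $\sigma(o)\in B_n$.

Given $r$ and $\varepsilon>0$, choose first $L$, then $n$, then $q$ so large that with probability at least $1-\varepsilon$ the following holds for all $v$ within distance $r$ of $o$. The $L$-ball around $\sigma(v)$ in $B$ contains $\sigma(w)$ for each neighbour $w$ of $v$, lies in $B_n$, and has no repeated label. In this event the $r$-balls around $o$ in $G$ and around $\sigma(o)$ in $\Phi(B_n)$ agree. So $G$ is a limit of sofic networks.
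\end{proof}

\begin{theorem}[\cite{BLS,EL}]\label{thm:trees}
Every unimodular network whose underlying graph is a tree is sofic.
\end{theorem}

Our rewirings come from tree-decompositions. A separation $\{A,B\}$ is \emph{proper} if $A\setminus B$ and $B\setminus A$ are non-empty, and $A\cap B$ is its \emph{separator}. Two separations are \emph{nested} if they can be written as $\{A,B\}$ and $\{C,D\}$ with $A\subseteq C$ and $B\supseteq D$. Otherwise they \emph{cross}.

\begin{lemma}\label{lem:td}
Let $\cN$ be a nested set of proper separations of a connected graph, such that each vertex lies in the separators of only finitely many of them. Then $\cN$ determines a tree-decomposition $(T,(V_r)_{r\in T})$ whose tree edges correspond bijectively to the members of $\cN$. Each vertex lies in finitely many parts.
\end{lemma}

This is the standard construction of a tree from nested separations~\cite{GK}. The finiteness conditions it needs hold because only finitely many members of $\cN$ separate two given vertices: their separators all meet a fixed path.

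Each edge of $T$ at $r$ gives a separation, whose side away from $r$ we call a \emph{branch} at $r$. The branch meets $V_r$ in its separator. The \emph{torso} at $r$ is the subgraph induced by $V_r$ with all these separators made complete.

Suppose that a connected locally finite graph is given on each part. To \emph{split} along the decomposition, take the disjoint union of these graphs. For each $rr'\in E(T)$ choose a random vertex of $V_r\cap V_{r'}$, and join its copies at $r$ and $r'$ by a new edge, a \emph{link}. The result is connected and locally finite, and its links are bridges.

\section{Non-planar graphs without $\Kinf$ minors}

We begin with the lemma that removes small separators.

\begin{lemma}\label{lem:sep}
Let $1\leq j\leq3$. Let $G$ have maximum degree at most $\Delta$, no $\Kinf$ minor, and no proper separation of order less than $j$.
\begin{enumerate}[(i)]
\item Each vertex lies in the separators of finitely many proper separations of order $j$, and each such separation crosses finitely many others.
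\item Let $\cN$ be a maximal nested set of such separations. Then each torso of the resulting tree-decomposition has maximum degree at most $2\Delta$, no $\Kinf$ minor, and no proper separation of order at most $j$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $S$ is the separator of a proper separation of order $j$, then every component of $G-S$ has neighbourhood $S$. So there are at most $\Delta$ components, and both sides of the separation are connected.

(i) If $v\in S$, then $S$ is a minimal $x$--$y$ separator for two neighbours $x,y$ of~$v$. There are finitely many minimal $x$--$y$ separators of size at most $j$, by induction on $j$: each contains a vertex $w$ of a fixed $x$--$y$ path, and the rest of it is a minimal $x$--$y$ separator in $G-w$.

Now let $\{A,B\}$ and $\{C,D\}$ be proper of order $j$, and let $Y\supseteq A\cap B$ be finite and connected. If $C\cap D$ misses $Y$, then $Y\subseteq C\setminus D$, say. The connected set $D$ then avoids $A\cap B$, say $D\subseteq A\setminus B$. Hence $B\subseteq C$, and the separations are nested. So all separations crossing $\{A,B\}$ have separators that meet $Y$.

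(ii) Consider the torso at $r$. A vertex $v\in V_r$ has a neighbour outside $V_r$ in each branch that contains $v$, and gains at most two edges from that branch. This gives the degree bound.

Suppose the torso has a proper separation of order at most $j$. The separator of each branch is complete in the torso, so it lies in one side. Add the branch to such a side. This gives a proper separation of $G$ with the same separator, necessarily of order $j$, which is nested with all of $\cN$. It separates two vertices of $V_r$, so it is not in $\cN$. This contradicts maximality.

Suppose finally that the torso has a $\Kinf$ minor. Choose a spanning tree of each branch set and one edge between any two branch sets. Assign each chosen edge that is not in $G$ to a branch containing its endvertices. If three edges are assigned to one branch, they form a triangle between three different branch sets, and we call this triple of branch sets bad. Each pair of branch sets lies in at most one bad triple, so we can greedily select infinitely many branch sets with no bad triple among them. After discarding the others, the edges assigned to any branch form a star. Contracting a component of $G-V_r$ in that branch onto the centre of the star creates these edges. Thus $\Kinf\preceq G$, a contradiction.
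\end{proof}

By (i), the set $\cN$ can be chosen invariantly. Next we show how finite complete minors combine to an infinite one. Statements of this kind go back to Robertson, Seymour and Thomas~\cite{RST}. We give a short proof, based on the following linking theorem. A \emph{$K^t$ model} is the family of branch sets of a $K^t$ minor.

\begin{theorem}[{\cite[(5.3)]{GM13}}]\label{thm:link}
Let $Z$ be a set of $z$ vertices in a finite graph $F$ with a $K^{2z}$ model. Suppose no separation $\{A,B\}$ of order less than $z$ has $Z\subseteq A$ and a branch set in $B\setminus A$. Then for every partition of $Z$ into non-empty sets $Z_i$ there are disjoint connected sets $T_i\subseteq V(F)$ with $T_i\cap Z=Z_i$.
\end{theorem}

\begin{lemma}\label{lem:clique}
Let $\omega$ be an end of a graph $H$. Suppose that for every $t$ there is a $K^t$ model whose branch sets are finite and each meet $t$ disjoint rays of $\omega$. Then $\Kinf\preceq H$.
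\end{lemma}

\begin{proof}
At stage $n$ we have disjoint, pairwise adjacent, finite connected sets $B_1,\dots,B_n$. We also have $2n$ disjoint rays of $\omega$ in $H':=H-\bigcup_i B_i$, two for each $B_i$, which start at neighbours of $B_i$. It suffices to reach stage $n+1$ by enlarging the $B_i$ and adding one more set.

The hypothesis of the lemma is inherited by $H'$. In particular, $\omega$ has arbitrarily many disjoint rays in $H'$. By Halin's rerouting argument (see the proof of \cite[Theorem~8.2.5]{DBook}), we can change the old rays, keeping their first vertices, and add $2n+2$ new ones, so as to obtain $z:=4n+2$ disjoint rays $R_1,\dots,R_z$ of $\omega$ in $H'$.

Take a $K^{2z}$ model in $H'$ whose branch sets each meet $z$ disjoint rays of $\omega$ in~$H'$. By Menger's theorem, each branch set is joined to each $R_i$ by $z$ disjoint paths in $H'$. Let $F$ be the finite graph formed by the model, these paths, and an initial segment of each $R_i$ that contains all vertices of $R_i$ used by the model or the paths. Let $Z$ consist of the first vertices of the old rays and the last vertices of the segments of the new rays. A set of fewer than $z$ vertices misses one of the segments, and also one of the paths from that segment to any given branch set. So Theorem~\ref{thm:link} applies.

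For $i\leq n$ let $Z_i$ consist of the first vertex of one ray belonging to $B_i$ and two vertices of $Z$ on new rays. Let $Z_{n+1}$ be the rest of $Z$. Replace $B_i$ by $B_i\cup T_i$ and put $B_{n+1}:=T_{n+1}$. The tails of the new rays beyond $F$ complete stage $n+1$.
\end{proof}

We also need the flat wall theorem~\cite{GM13,KTW} in Chuzhoy's version for bounded degree, which has no apex vertices. A \emph{$Q$-reduction} of a graph arises by repeating the following step: take a separation $\{A',B'\}$ of order at most $3$ with $Q\subseteq A'$, delete $B'\setminus A'$, and make $A'\cap B'$ complete.

\begin{theorem}[\cite{Chu}]\label{thm:flat}
For all $t,r,\Delta\geq3$ there is an $R$ with the following property. If $W$ is an $R$-wall in a finite graph $J$ of maximum degree at most $\Delta$, then one of the following holds.
\begin{enumerate}[(a)]
\item $J$ has a $K^t$ model in which each branch set meets $t$ rows or $t$ columns of~$W$.
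\item There are an $r$-subwall $W'$ of $W$ with outer cycle $D$, and a separation $\{A,B\}$ of $J$ with $V(W')\subseteq B$, $A\cap B\subseteq V(D)$ and $|A\cap B|\geq4$, such that some $(A\cap B)$-reduction of $J[B]$ is planar.
\end{enumerate}
\end{theorem}

Let $H$ be a connected graph with a finite non-planar subgraph, and let $s$ be the least order of such a subgraph. Let $X$ be the set of all vertices that lie in a non-planar subgraph of order $s$. Give the vertices of $X$ independent uniform labels in $[0,1]$, and assign each vertex of $H$ to the nearest vertex of $X$, breaking ties by least label. The vertices assigned to $x\in X$ form a connected set, the \emph{cluster} with \emph{centre} $x$. Let $H^*$ be the graph on $X$ obtained by contracting the clusters.

\begin{lemma}\label{lem:wall}
If $H$ is $4$-connected, has bounded degree and has no $\Kinf$ minor, then all ends of all subgraphs of $H^*$ are thin.
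\end{lemma}

\begin{proof}
Suppose not. By Halin's grid theorem~\cite{DBook}, $H^*$ contains an infinite wall whose rows and columns are rays. Since walls have maximum degree $3$, it lifts to an infinite wall $W_\infty\subseteq H$, by choosing a suitable tree in each cluster. Disjoint cycles of $W_\infty$ come from disjoint cycles of $H^*$, so no cluster meets two of them.

For $v\in W_\infty$ let $L_v$ be the union of a path from $v$ to its centre $x$ inside its cluster and a non-planar subgraph of order $s$ containing $x$. The latter is connected, by the minimality of $s$. Hence
\begin{equation}\label{Lv}
\parbox{0.8\textwidth}{$L_v$ is connected and non-planar, and it meets at most $s+1$ members of any family of disjoint cycles of $W_\infty$.}
\end{equation}

Choose $r$ so large that every $r$-wall has a vertex $v$ and $s+2$ disjoint cycles each of which separates $v$ from the outer cycle in every plane drawing of the wall. (Take concentric cycles around a central vertex. For each of them, the bridge containing $v$ overlaps the bridge containing the outer cycle.)

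Given $t\geq 3$, let $R$ be as in Theorem~\ref{thm:flat} and let $W$ be an $R$-subwall of $W_\infty$. Put $J_0:=W\cup\bigcup_{v\in W}L_v$. For each $u\in J_0$ and each set $Q$ of four other vertices of $W$, the $4$-connected graph $H$ contains a $u$--$Q$ fan of four paths. Let $J$ be the finite graph obtained by adding these fans to $J_0$.

Suppose that (b) holds. Every vertex $u$ of $J_0$ in $B\setminus A$ sends a fan of four paths to $A\cap B$ in $J[B]$. So a reduction step cannot delete $u$. Moreover, $u$ still has such a fan after the step, because the new edges replace any subpaths through the deleted set. It follows that $J_0[B]$ is a subgraph of the final reduction, and is therefore planar.

Take $v$ and the $s+2$ cycles in $W'$. As $L_v$ is non-planar, it is not contained in $J_0[B]$. So it contains a path in $J_0[B]$ from $v$ to $A\cap B\subseteq V(D)$. By planarity this path meets all $s+2$ cycles, contrary to~\eqref{Lv}.

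Thus (a) holds for every $t$. The rows of $W$ extend to disjoint rays of $W_\infty$, and so do its columns. All these rays belong to one end of $H$, so Lemma~\ref{lem:clique} gives $\Kinf\preceq H$, a contradiction.
\end{proof}

It remains to replace graphs with thin ends by trees. Write $\partial Y$ for the set of edges leaving a vertex set $Y$. In a connected graph, call $Y$ a \emph{shore} if $\partial Y$ is finite and both $Y$ and its complement are non-empty and connected. The following is the treeability criterion of Chen, Poulin, Tao and Tserunyan, in the language of unimodular graphs.\footnote{It is stated in~\cite{CPTT} for Borel graphs and finitely separating families of cuts that are dense towards ends. Independent uniform vertex labels turn a unimodular graph into a Borel graph~\cite{AL}. By~\cite{JKL}, the tree can be taken to be locally finite.}

\begin{theorem}[\cite{CPTT}]\label{thm:CPTT}
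Let $\mathcal Y$ be an invariant family of shores of a unimodular graph $P$, closed under complements. Suppose that each edge lies in $\partial Y$ for only finitely many $Y\in\mathcal Y$. Suppose also that for every end $\omega$ and every finite vertex set $F$, some $Y\in\mathcal Y$ avoids $F$ and contains a ray of $\omega$. Then there is an invariant locally finite tree with vertex set $V(P)$.
\end{theorem}

\begin{lemma}\label{lem:thin}
If $P$ is a unimodular graph of bounded degree all of whose ends are thin, then there is an invariant locally finite tree with vertex set $V(P)$.
\end{lemma}

\begin{proof}
Call a shore $Y$ \emph{reducible} if there is a vertex set $U$ such that more than $|\partial U|$ edges of $\partial Y$ have both endvertices in $U$, and more than $|\partial U|$ have both outside $U$. In that case $|\partial(Y\cap U)|$ and $|\partial(Y\setminus U)|$ are smaller than $|\partial Y|$. We apply Theorem~\ref{thm:CPTT} to the family of irreducible shores.

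Let $\omega$ and $F$ be given, where we may take $F$ non-empty and connected. Among the sets $Y$ with finite $\partial Y$ that avoid $F$ and contain a ray of $\omega$, choose one with $|\partial Y|$ minimum. Then $Y$ is connected. Its complement is connected too, since a component not containing $F$ could be added to $Y$. And $Y$ is irreducible, since for any $U$ with finite $\partial U$ one of $Y\cap U$ and $Y\setminus U$ contains a ray of $\omega$.

Now suppose that an edge $e$ lies in $\partial Y_i$ for distinct irreducible shores $Y_1,Y_2,\dots$. Passing to a subsequence, we may assume that the $Y_i$ converge pointwise to a set $Y$, with $e\in\partial Y$. If $\partial Y$ is finite, then $\partial Y\subseteq\partial Y_i$ for large $i$. As $\partial Y_i$ is a minimal non-empty cut, this forces $Y_i=Y$ for large $i$, which is impossible.

So $\partial Y$ is infinite, and it accumulates at some end $\omega$. Since $\omega$ is thin and the degrees are bounded, Menger's theorem gives an $h$ such that every finite vertex set is avoided by some $U$ that contains a ray of $\omega$ and has $|\partial U|\leq h$. Choose $U$ to avoid the endvertices of $h+1$ edges of $\partial Y$. Infinitely many edges of $\partial Y$ lie inside $U$. So $U$ shows that $Y_i$ is reducible for large $i$, a contradiction.
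\end{proof}

\section{Planar graphs and their covers}

A \emph{rotation system} orders the edges at each vertex cyclically, and a \emph{map} $M$ is a connected graph with a rotation system. Gluing a disc to each finite facial walk and a half-plane to each infinite one gives an oriented surface $S(M)$. The group $H_1(S(M);\mathbb Z_2)$ is the cycle space of $M$ modulo the finite face boundaries. If it is trivial, then $S(M)$ is a sphere or a plane, and $M$ is \emph{simply connected}.

The intersection number modulo $2$ of two cycles in $S(M)$ depends only on the rotations at their common vertices. We call $M$ \emph{planar} if all these numbers vanish, as they do for a graph drawn in the plane. Each cycle of a planar map cuts $S(M)$ into two connected open \emph{sides}.

\begin{theorem}[\cite{AHNR}]\label{thm:AHNR}
The free uniform spanning forest of a simply connected unimodular map $M$ of bounded degree is connected. If $M$ is infinite, then $d_F(M)=\E\sum_f(1-2/|f|)$, where the sum is over the corners at $o$ and $|f|\leq\infty$ is the length of the face at that corner.
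\end{theorem}

The next lemma extends the existence of an invariant spanning tree, up to rewiring, to certain maps that are not simply connected.

\begin{lemma}\label{lem:cycles}
Let $M$ be a unimodular planar map of bounded degree. Let $\cC$ be an invariant family of induced cycles of bounded length that generates the cycle space. Suppose that any two members of $\cC$ are disjoint or intersect in a path. Then $M$ has a rewiring that is a tree.
\end{lemma}

\begin{proof}
Each $C\in\cC$ with vertices on both sides defines a proper separation with separator $V(C)$. Let $\cN$ be the set of these separations.

For distinct $C,C'\in\cC$, the subset $C'\setminus C$ of $S(M)$ is connected, so it lies in one side of $C$. Let $U$ be the other side of $C$, and let $U'$ be the side of $C'$ that misses $C$. The connected set $U$ avoids $C'$ and has $C\setminus C'$ in its closure, so it is disjoint from $U'$. Hence $\cN$ is nested.

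Each vertex lies on boundedly many members of $\cC$. So Lemma~\ref{lem:td} gives a tree-decomposition in which each vertex lies in boundedly many parts. Let $M_r$ be the subgraph induced by $V_r$, with the inherited rotation system. It is connected, since a path that leaves $V_r$ into a branch $b$ can be rerouted along the cycle $C_b$ that separates $b$ from $V_r$. We claim that $M_r$ is simply connected.

Let $Z$ be a cycle of $M_r$, and write it as a sum of members of $\cC$. As seen above, each term lies in $M_r$ or in a branch at $r$. Let $Z_b$ be the sum of those terms that lie in the branch $b$ but not in $M_r$. An edge of $b$ with an endvertex outside $V_r$ occurs neither in $Z$ nor in any other term, so it is not in $Z_b$. Thus $Z_b$ is an even subgraph of the induced cycle $C_b$, and $Z_b\in\{\emptyset,C_b\}$. So $Z$ is a sum of members of $\cC$ that lie in $M_r$.

Each such member $C$ has a side that contains no vertex of $M_r$. As $C$ is induced, this side contains no edge of $M_r$ either. So $C$ bounds a face of $M_r$, and the claim follows.

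By Theorem~\ref{thm:AHNR}, independent free uniform spanning forests of the $M_r$ are spanning trees. Splitting along the decomposition with these trees on the parts gives the desired rewiring.
\end{proof}

\begin{theorem}\label{thm:planar}
Every unimodular network $G$ with an invariant planar rotation system is sofic.
\end{theorem}

\begin{proof}
Deleting all edges at vertices of degree greater than $\Delta$, and letting $\Delta\to\infty$, we may assume that the degrees are bounded.

Fix $\ell\in\N$. Colour the edges invariantly with finitely many positive integers so that edges within distance $2\ell$ get different colours. Give an edge of colour $c$ the weight $1+2^{-c}$. Then distinct paths of weight at most $\ell$ with the same endvertices have different weights, and only finitely many weights up to $\ell$ occur.

Let $\cC$ be the set of those cycles of weight at most $\ell$ that contain the lightest path between any two of their vertices. These cycles are induced, since an edge is lighter than any other path between its endvertices. The intersection of two of them is connected, so it is empty or a path.

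Glue a disc along each member of $\cC$. Let $\tilde G$ be the $1$-skeleton of the universal cover of the resulting complex, rooted at a lift of $o$, with the marks and the rotation system lifted from $G$. The members of $\cC$ lift to cycles. The set $\tilde\cC$ of all their lifts generates the cycle space of $\tilde G$, because the cover is simply connected.

\smallskip
\emph{The network $\tilde G$ is unimodular.} By \cite[Proposition~2.2]{AL}, it suffices to check~\eqref{mtp} for functions supported on adjacent pairs. The deck transformations act transitively on the lifts of an oriented edge. So such a function on $\tilde G$ descends to one on $G$, with the same two sums in~\eqref{mtp}.

\smallskip
\emph{As $\ell\to\infty$, the network $\tilde G$ converges to $G$.} We show by induction on the weight that every cycle $C$ of weight at most $\ell$ is null-homotopic in the complex. If $C\notin\cC$, then some lightest path between two of its vertices leaves $C$. It has a subpath that meets $C$ only in its endvertices and is lighter than both arcs of $C$ between them. This subpath splits $C$ into two lighter cycles, and induction applies. Hence all closed walks with at most $\ell/2$ edges lift to closed walks. So the $r$-balls around the roots of $\tilde G$ and $G$ agree whenever $2r+1\leq\ell/2$.

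\smallskip
\emph{The family $\tilde\cC$ satisfies the hypotheses of Lemma~\ref{lem:cycles}.} Each of its members projects isomorphically onto an induced cycle of $G$, and so is induced. Let $\tilde C\neq\tilde C'$ be members that meet. By uniqueness of lifts, their projections $C,C'$ are distinct, and $\tilde C\cap\tilde C'$ is a single lift of the path $C\cap C'$. The rotations along this path are the same in $\tilde G$ as in $G$. So $\tilde C$ and $\tilde C'$ have the same intersection number as $C$ and $C'$, namely zero. Self-intersection numbers vanish on any oriented surface. Since $\tilde\cC$ generates the cycle space, the map $\tilde G$ is planar.

\smallskip
Thus $\tilde G$ has a rewiring that is a tree. By Theorem~\ref{thm:trees} and Lemma~\ref{lem:transfer} it is sofic, and hence so is the limit $G$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
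Let $G$ be a unimodular network that almost surely has no $\Kinf$ minor. We have to show that $G$ is sofic. As in the last proof, we may assume that its degrees are bounded.

Apply Lemma~\ref{lem:sep} with $j=1$ and an invariant choice of $\cN$, and split $G$ along the resulting decomposition, using the torsos as the graphs on the parts. Call the components left after deleting the links \emph{pieces}. Do the same in every piece with $j=2$, and then with $j=3$, each time reattaching the old links to random copies of their endvertices.

We obtain a rewiring $B$ of $G$ whose links are bridges. Its pieces have bounded degree and no $\Kinf$ minor. Each of them is $4$-connected or is a complete graph on at most four vertices. By Lemma~\ref{lem:transfer}, it suffices to fix $n$ and an invariant marking of $B_n$, and to show that this network is sofic.

If all finite subgraphs of a piece are planar, then the piece has a plane drawing. Its rotation system is unique up to reversal, by Whitney's theorem for infinite graphs~\cite{Im}. We choose one of the two by a fair coin, independently for each such piece.

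In every other piece $H$ form the clusters of Lemma~\ref{lem:wall}. Each cluster meets $B_n$ in a finite set. To see this, let every $v\in V(G)$ send, for each of its copies in $B_n$ that lies in a cluster, unit mass to the vertex of $G$ underlying the centre. No vertex sends more than $n$, so by~\eqref{mtp} no vertex receives infinite mass.

Delete from $B_n$ all edges at vertices whose cluster has more than $N$ vertices in $B_n$, and call the resulting network $B'$. It converges to $B_n$ as $N\to\infty$, so it is enough to prove that $B'$ is sofic.

Let $P$ be a component of $H\cap B'$, where $H$ is a non-planar piece. The clusters partition $V(P)$ into classes of at most $N$ vertices. Identifying each class with a random representative gives a connected graph of bounded degree, which is isomorphic to a subgraph of $H^*$. By Lemma~\ref{lem:wall} its ends are thin. So Lemma~\ref{lem:thin} provides an invariant locally finite tree on the representatives. Join every other vertex of $P$ to the representative of its class, and replace $P$ by the resulting tree.

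Doing this for all such $P$ gives a rewiring $B''$ of each component of $B'$, with one copy of each vertex. Give the new trees random rotation systems, keep the rotations in the planar pieces, and insert the links at random positions. The links are still bridges, so every cycle of $B''$ lies in a single planar piece. Hence this invariant rotation system is planar.

By Theorem~\ref{thm:planar}, every invariant marking of $B''$ is sofic. By Lemma~\ref{lem:transfer}, so is $B'$.
\end{proof}

\section{Proof of Theorem~\ref{thm:degree}}\label{sec:degree}

A unimodular graph is \emph{hyperfinite} if there is an invariant sequence of partitions of its vertex set into finite classes, each refining the next, such that any two vertices eventually share a class.

\begin{lemma}\label{lem:hyp}
Let $H$ be an invariant connected locally finite graph on a non-empty subset of the vertices of an infinite unimodular graph $G$. Suppose there is an $h$, possibly random, such that every finite subset of $V(H)$ lies in a finite set $Y$ with $|N_H(Y)|\leq h$. Then $G$ is hyperfinite.
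\end{lemma}

\begin{proof}
Take $h$ minimal and let $\varepsilon>0$. Colour the finite non-empty sets $Y$ with $|N_H(Y)|\leq h$ invariantly by natural numbers, so that intersecting sets get different colours. This is possible because the sets of any one diameter have a locally finite intersection graph. Go through the colours in order, and accept $Y$ if at least $h/\varepsilon$ of its vertices lie in no previously accepted set.

Let $Z$ be the union of the neighbourhoods of the accepted sets. Charging each neighbourhood to the newly covered vertices, we get $\mathbb P(o\in Z)\leq\varepsilon$ from~\eqref{mtp}. Fewer than $h/\varepsilon$ vertices of $H$ stay uncovered, as otherwise a further set would have been accepted. Since they form an invariant set, there are none. So every component of $H-Z$ lies in an accepted set, and is finite.

Let $Z_i$ be such a set for $\varepsilon=2^{-i}$. By the Borel--Cantelli lemma, each vertex lies in finitely many $Z_i$. The components of $H-\bigcup_{i\geq n}Z_i$, with singletons for the deleted vertices, therefore give suitable partitions of $V(H)$. Pull them back along an invariant map $V(G)\to V(H)$ to a nearest vertex, whose fibres are finite.
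\end{proof}

For an infinite unimodular graph of bounded degree, $(d_F-2)/2$ is the first $\ell^2$-Betti number of the associated equivalence relation~\cite{Gab2,Lyo}. Gaboriau's induction formula thus takes the following form.

\begin{theorem}[\cite{Gab1}]\label{thm:Gab}
Let $G$ be an infinite unimodular graph, and let $H$ be an invariant connected graph on a non-empty set $U\subseteq V(G)$, both of bounded degree. With $p:=\mathbb P(o\in U)$ we have $d_F(G)-2=p\,(d_F(H)-2)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:degree}]
Suppose that almost surely $G$ has no $\Kinf$ minor and all its finite subgraphs have average degree at most $m$. Then $m\geq0$, and we show that $d(G)\leq3d_F(G)+m$. This inequality is linear in the law of $G$, so we may condition on each of the cases below separately.

If $G$ is hyperfinite, then $d(G)\leq m$. Indeed, by~\eqref{mtp} the expected number of neighbours of $o$ in its own class is the expected average degree of that class, and the former tends to $d(G)$. A unimodular graph with at least three ends has no isolated end~\cite[Proposition~6.10]{AL}, so it has uncountably many. Finite and two-ended unimodular graphs are hyperfinite~\cite{AL,JKL}. We may thus assume that $G$ has one end.

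Apply Lemma~\ref{lem:sep} with $j=1$. Each separation in $\cN$ has exactly one infinite side, and we direct the corresponding tree edge towards it. No node has two outgoing edges, so all edges point to one end or to one node of the tree. In the first case the finite sides along a directed ray exhaust the graph, and $G$ is hyperfinite by Lemma~\ref{lem:hyp}. In the second case all branches at that node are finite, and its torso is infinite and one-ended. Repeat the argument in this torso with $j=2$, and then with $j=3$.

Unless $G$ is hyperfinite, we obtain an invariant one-ended $4$-connected graph $H\supseteq G[U]$ on a set $U\subseteq V(G)$, which has bounded degree and no $\Kinf$ minor. Every component of $G-U$ is finite and has at most three neighbours. This last property persists through the three steps because the neighbourhood of each component is complete in the current torso.

Suppose that $H$ is not planar. Its clusters are finite by~\eqref{mtp}, so $H^*$ is locally finite and one-ended. Its end is thin by Lemma~\ref{lem:wall}. By Menger's theorem $H^*$ satisfies the hypothesis of Lemma~\ref{lem:hyp}, and again $G$ is hyperfinite.

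So let $H$ be planar, with one of its two rotation systems chosen at random. As $H$ has one end, each cycle has a side with finitely many vertices, and is thus a sum of finite face boundaries. So $H$ is simply connected. Its faces have length at least $3$, so Theorem~\ref{thm:AHNR} gives $d(H)\leq3d_F(H)$.

A component $K$ of $G-U$ is incident with at most $(m/2+3)|K|$ edges. By~\eqref{mtp} and Theorem~\ref{thm:Gab},
\begin{align*}
d(G)&\leq p\,d(H)+(1-p)(m+6)\\
&\leq3\bigl(d_F(G)-2+2p\bigr)+(1-p)(m+6)\\
&=3d_F(G)+(1-p)m\ \leq\ 3d_F(G)+m.\qedhere
\end{align*}
\end{proof}

\end{document}
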